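\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\g{\mathfrak g}\def\n{\mathfrak n}\def\s{\mathfrak s}
\def\CS{\mathcal S}\def\CE{\mathcal E}
\def\Ga{\Gamma}\def\La{\Lambda}\def\eps{\varepsilon}\def\ph{\varphi}
\def\Ad{\operatorname{Ad}}\def\ad{\operatorname{ad}}\def\vol{\operatorname{vol}}
\def\jb#1{\langle #1\rangle}
\def\prf{\noindent{\bf Proof: }}
\def\qed{\hfill$\square$\medskip}

\begin{document}
\title{Fourier non-uniqueness for square roots of arbitrary lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The componentwise square root of a lattice in $\R^n$, $n\ge 2$, is shown never to be a Fourier uniqueness set, however dense the lattice. This settles a question of Radchenko and Stoller, by way of the zeroth homology of dense subgroups of Lie groups with coefficients in smooth representations.
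\end{abstract}

\noindent Mathematics Subject Classification: 42B10, 22E40, 11F27

\section*{Introduction}

Let $Z_1,Z_2$ be subsets of $\R^n$ and let $\hat f(\xi)=\int f(x)e^{-2\pi i\,x\cdot\xi}dx$. One calls $(Z_1,Z_2)$ a \emph{Fourier uniqueness pair} if $f=0$ is the only Schwartz function with $f|_{Z_1}=0$ and $\hat f|_{Z_2}=0$. Radchenko and Viazovska \cite{RV} found an interpolation formula which recovers an even Schwartz function on the line from the values of $f$ and $\hat f$ at the points $\sqrt m$, $m=0,1,2,\dots$. Related formulas exist for radial functions and for spheres \cite{CKMRV,St}, and in many cases uniqueness is decided by the density of the nodes \cite{Ad,KNS}.

The direct analogue of the points $\sqrt m$ in several variables is the set
$$
\sqrt\La=\{x\in\R^n:(x_1^2,\dots,x_n^2)\in\La\},
$$
where $\La\subset\R^n$ is a lattice. Radchenko and Stoller \cite{RS} raised the question whether for $n\ge2$ there is an interpolation formula with nodes $(\sqrt{\La_1},\sqrt{\La_2})$. They consider the group $\Ga\subset{\rm PSL}_2(\R)^n$ generated by the upper unipotent matrices with entries in $2\La_1^\vee$ and the lower ones with entries in $2\La_2^\vee$, where $\La^\vee$ is the dual lattice. They show that there is no formula \emph{if $\Ga$ is discrete}. They also prove non-uniqueness for the inverse different of a totally real field and for certain rescalings of it. Discreteness is exceptional: by \cite{BM} it forces $\La_1$ to split or $\Ga$ to be arithmetic. Our results answer the question for all lattices.

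By an \emph{affine lattice} we mean a translate of a lattice of full rank. We say that $f$ has \emph{Gaussian decay} if $|f(x)|+|\hat f(x)|\le Ce^{-c|x|^2}$ for some $C,c>0$.

\begin{theorem}\label{roots}
Let $n\ge2$ and let $\La_1,\La_2\subset\R^n$ be any affine lattices. There is an infinite dimensional space of Schwartz functions $f$, even in each variable and of Gaussian decay, with
$$
f|_{\sqrt{\La_1}}=0,\qquad \hat f|_{\sqrt{\La_2}}=0.
$$
If $\La_1=\La_2$, one can in addition require $\hat f=f$, or $\hat f=-f$.
\end{theorem}

The set $\sqrt\La$ has about $cR^{2n}$ points in the ball of radius $R$, and $c$ can be arbitrarily large. Adve \cite{Ad} has constructed uniqueness sets with $O(R^{2n})$ points, so the theorem is not explained by the number of nodes. If $\Ga$ is not discrete, the values of $f$ and $\hat f$ at the nodes can even be prescribed independently, see Corollary \ref{free}.

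The reason behind Theorem \ref{roots} is that ${\rm PSL}_2(\R)^n$ has higher rank, and the natural statement is more general. A non-zero linear space $W$ of real symmetric $d\times d$ matrices is a \emph{Jordan triple} if $ABA\in W$ for all $A,B\in W$. We call it \emph{non-degenerate} if
\begin{itemize}
\item[(a)] no vector $x\neq0$ is annihilated by all of $W$, and
\item[(b)] for some $x\in\R^d$ the map $A\mapsto Ax$ is injective on $W$.
\end{itemize}
Put $q_A(x)=x^tAx$ and define $Q:\R^d\to W^*$ by $Q(x)(A)=q_A(x)$. Let $H$ be the group of orthogonal matrices commuting with $W$. For the diagonal matrices, $Q^{-1}(\La)=\sqrt\La$. Other examples of $Q$ are the componentwise square on $\R^r\times\C^s$, the map $(|x_1|^2,\dots,|x_n|^2)$ on $\R^{d_1}\times\dots\times\R^{d_n}$, and the Gram matrix of $n$ vectors in $\R^m$, $m\ge n$. Our main result is a dichotomy.

\begin{theorem}\label{main}
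Let $W$ be a non-degenerate Jordan triple. For affine lattices $\La_1,\La_2\subset W^*$ put $Z_j=Q^{-1}(\La_j)$.
\begin{itemize}
\item[{\rm(i)}] Suppose $W$ contains a singular matrix other than $0$. Then for all $\La_1,\La_2$ there is an infinite dimensional space of $H$-invariant Schwartz functions of Gaussian decay with $f|_{Z_1}=0$ and $\hat f|_{Z_2}=0$.
\item[{\rm(ii)}] Otherwise there is $\eps>0$ such that $(Z_1,Z_2)$ is a Fourier uniqueness pair whenever $\La_1$ and $\La_2$ are $\eps$-dense in $W^*$.
\end{itemize}
\end{theorem}

Gerbelli-Gauthier and Venkatesh \cite{GV} have interpreted the theorem of \cite{RV} in terms of the cohomology of a Fuchsian lattice with coefficients in the Weil representation, and they ask about groups which are not lattices. We adopt this point of view. The new ingredient is Theorem \ref{dense}. It says that a dense subgroup of a semisimple group has the same coinvariants as the Lie algebra in every smooth Fr\'echet representation, with no closures taken. For discrete groups we use the method of \cite{RS}.

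One might hope that other systems of quadratic forms do better. In Section 1 we show that for $d\ge3$ discrete sets defined by the integrality of $d$ quadratic forms never carry an interpolation formula with polynomially bounded coefficients, even if derivatives are allowed. We do not know whether these sets always fail to be uniqueness pairs. Nor do we know whether in Theorem \ref{roots} one can always require vanishing to a given higher order.

\section{Interpolation formulas}

This section is independent of the later ones. It shows by a count of dimensions what goes wrong in several variables. Write $\jb x=(1+|x|^2)^{1/2}$ and let $\CS$ be the Schwartz space of $\R^d$. A \emph{quadratic map} $\R^d\to\R^d$ is a $d$-tuple of real quadratic forms.

Let $Z_1,Z_2$ be discrete sets of polynomial growth. Suppose that $f(x)$ can be expressed as a series in the derivatives of bounded order of $f$ on $Z_1$ and of $\hat f$ on $Z_2$, with coefficients growing at most polynomially in $x$ and in the node. Then there are $C,N$ such that for all $f\in\CS$,
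\begin{equation}\label{stable}
\sup_x\jb x^{-N}|f(x)|\le C\sum_{|\alpha|\le N}\Big(\sup_{x\in Z_1}\jb x^N|\partial^\alpha f(x)|+\sup_{\xi\in Z_2}\jb\xi^N|\partial^\alpha\hat f(\xi)|\Big).
\end{equation}

\begin{theorem}\label{noformula}
Let $Q_1,Q_2:\R^d\to\R^d$ be quadratic maps such that the sets $Z_j=Q_j^{-1}(\Z^d)$ are discrete. Let $J_j$ be the Jacobian determinant of $Q_j$. Assume that $d\ge3$, or that $d=2$ and $J_1$ vanishes at some $x\ne0$. Then (\ref{stable}) fails for all $C$ and $N$.
\end{theorem}

The count is of the kind used by Landau \cite{La} and, for Fourier interpolation on the line, by Kulikov \cite{Ku}. It rests on a topological fact.

\begin{lemma}\label{volume}
For every $\eta>0$ the set $\{|J_1|<\eta\}$ has infinite volume.
\end{lemma}

\prf
We drop the index. As $J$ is homogeneous of degree $d$, the volume equals $\frac\eta d\int_{S^{d-1}}|J|^{-1}$. Suppose it is finite. Then $1/|J|$ is locally integrable away from $0$. Let $\mathcal C$ be the cone $\{J=0\}$.

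If $\mathcal C$ has codimension one, it contains a smooth hypersurface $M$, and $|J|=O({\rm dist}(\cdot,M))$ contradicts integrability. This settles $d=2$, so let $d\ge3$. If $\mathcal C$ has codimension two, its complement is connected and $J$ does not change sign. Then $|J|=O({\rm dist}(\cdot,M)^2)$ near a submanifold $M\subset\mathcal C$ of codimension two, which is again impossible. Hence $\dim\mathcal C\le d-3$.

The cone $Q^{-1}(0)$ is discrete, so it is $\{0\}$ and $Q$ is proper. Thus $Q(\mathcal C)$ is a closed semialgebraic set of codimension at least three, and its complement $Y$ is simply connected. Since $Q$ is a local diffeomorphism outside $\mathcal C$, the complement of $X=Q^{-1}(Y)$ also has codimension at least three. So $X$ is connected. The proper local diffeomorphism $Q:X\to Y$ is a covering, hence injective. This contradicts $Q(-x)=Q(x)$.
\qed

\noindent{\bf Proof of Theorem \ref{noformula}:}
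The fibres of $Q_j$ over $\Z^d$ are discrete. By Milnor's bound on the Betti numbers of a real variety \cite{Mi}, they have at most $C_0=2\cdot3^{d-1}$ points. So for compact $K$,
$$
\limsup_{R\to\infty}R^{-2d}\,\#(Z_j\cap RK)\le C_0\vol(Q_j(K))\le C_0\int_K|J_j|.
$$
Let $K_2=[-2,2]^d$. Let $K_1$ be a finite union of disjoint cubes $c_i+[-a,a]^d$ inside $\{|J_1|<\eta\}$, of total volume $v$. By the lemma we can take first $\eta$ so small and then $v$ so large that
$$
(N+1)^d\,C_0\Big(\eta v+\int_{K_2}|J_2|\Big)<v.
$$
Let $\psi\in C_c^\infty((-a,a)^d)$ be equal to $1$ on $[-\frac a2,\frac a2]^d$ and consider the functions
$$
\psi(x/R-c_i)\,e^{2\pi i\,x\cdot\nu},\qquad \nu\in(aR)^{-1}\Z^d\cap[-R,R]^d.
$$
Their number is $(v+o(1))R^{2d}$. For large $R$ there is therefore a linear combination $f$, with largest coefficient of modulus one, such that for $|\alpha|\le N$ we have $\partial^\alpha f=0$ on $Z_1\cap RK_1$ and $\partial^\alpha\hat f=0$ on $Z_2\cap RK_2$.

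The support of $f$ lies in $RK_1$. For $\xi\notin RK_2$ we have $|\xi-\nu|_\infty\ge|\xi|_\infty/2\ge R$. By the rapid decay of $\hat\psi$, the right hand side of (\ref{stable}) is $O(R^{-M})$ for every $M$. On one of the cubes $R(c_i+[-\frac a2,\frac a2]^d)$, however, $f$ is a trigonometric polynomial with a Fourier coefficient of modulus one. So the left hand side is at least a constant times $R^{-N}$.
\qed

\section{Jordan triples and discrete groups}

Let $W$ be a non-degenerate Jordan triple. For $A\in W$ consider the elements
$$
X_A=\begin{pmatrix}0&A\\0&0\end{pmatrix},\qquad Y_A=\begin{pmatrix}0&0\\A&0\end{pmatrix}
$$
of $\mathfrak{sp}_{2d}(\R)$. They form abelian subalgebras $\n$ and $\bar\n$. Let $\g$ be the Lie algebra generated by these.

\begin{lemma}\label{algebra}
The algebra $\g$ is semisimple, $\n$ is the nilradical of a parabolic subalgebra, and every non-zero ideal meets $\n$ non-trivially. If $W$ contains a singular matrix other than $0$, the real rank of $\g$ is at least two.
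\end{lemma}

\prf
We have $[[X_A,Y_B],X_C]=X_{ABC+CBA}$, and $ABC+CBA\in W$ by polarization. This and the transposed identity give a grading $\g=\bar\n\oplus[\n,\bar\n]\oplus\n$ in degrees $-1,0,1$. Being stable under transposition, $\g$ is reductive. A symmetric matrix $A$ is a linear combination of $A^3,A^5,\dots$, so the identity shows $\n\subset[\g,\g]$. The same holds for $\bar\n$, whence $\g$ is semisimple.

The grading is therefore the eigenspace decomposition of $\ad h$ for a unique $h\in\g$, and by uniqueness $h^t=h$. This gives the second claim. Every ideal $\s$ is graded, and $\ad h$ has trace zero on it. If $\s\cap\n=0$, it follows that $\s\cap\bar\n=0$. Then $\n$ and $\bar\n$ lie in the complementary ideal, so $\s=0$.

The map $X\mapsto-X^t$ is a Cartan involution, and the symmetric elements $h$ and $[X_A,Y_A]={\rm diag}(A^2,-A^2)$ commute. If the real rank is one, they are proportional. Then all non-zero $A\in W$ have the same kernel, which is zero by (a).
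\qed

We recall the Weil representation, see \cite[Chapter 4]{Fo}. The metaplectic double cover of ${\rm Sp}_{2d}(\R)$ acts smoothly on $\CS$. The element $n(A)=\exp(2X_A)$ multiplies $f$ by $e^{2\pi iq_A}$, and $\bar n(A)=\exp(-2Y_A)$ multiplies $\hat f$ by $e^{2\pi iq_A}$. For $\tau$ in the Siegel upper half space let $\ph_\tau(x)=e^{\pi i\,x^t\tau x}$. These Gaussians are linearly independent, and $g\ph_\tau$ is a non-zero multiple of $\ph_{g\tau}$.

Let $G$ be the connected Lie subgroup of the metaplectic group with Lie algebra $\g$. It has finite center and, by the lemma, no compact factors. The orbit $D=G\cdot iI$ is its symmetric space, on which $\Ad(G)$ acts faithfully. The convolution algebra $\CE'(G)$ of compactly supported distributions acts on $\CS$. It contains $G$ as the Dirac measures and $\g$ as derivatives at the identity. Put
$$
V=\CE'(G)\,\ph_{iI}.
$$
An element of $V$ is obtained by applying a compactly supported distribution on $D$ to $\tau\mapsto\ph_\tau$, so it has Gaussian decay. It is $H$-invariant, since $H$ commutes with all $n(A)$ and $\bar n(A)$.

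Now let $\La_1,\La_2\subset W^*$ be affine lattices and $Z_j=Q^{-1}(\La_j)$. Let $L_j$ be the lattice of all $A\in W$ for which $\lambda\mapsto e^{2\pi i\lambda(A)}$ is constant on $\La_j$, and call this constant $\chi_j(A)$. Let $F=L_1*L_2$ be the free product. The maps $n$ on $L_1$ and $\bar n$ on $L_2$ define a homomorphism $\rho:F\to G$, and the $\chi_j$ define a character $\chi$ of $F$. We set
$$
\Ga=\rho(F),\qquad I_1=\{f\in\CS:f|_{Z_1}=0\},\qquad I_2=\{f\in\CS:\hat f|_{Z_2}=0\}.
$$
Since $\Ad n(A)$ and $\Ad\bar n(A)$ are polynomial in $A$, the group $\Ad(\Ga)$ is Zariski dense in $\Ad(G)$. By definition,
\begin{equation}\label{nodes}
(n(A)-\chi_1(A))\CS\subset I_1\quad(A\in L_1),\qquad(\bar n(A)-\chi_2(A))\CS\subset I_2\quad(A\in L_2).
\end{equation}

We shall use the main theorem of Benoist and Miquel \cite{BM} in the following form. Let $\mathbf G$ be a Zariski connected adjoint semisimple real algebraic group of real rank at least two. Suppose that a discrete Zariski dense subgroup of $\mathbf G(\R)$ contains a lattice $\Delta$ in the unipotent radical of a proper parabolic subgroup. Then either this subgroup is an irreducible arithmetic lattice, or $\mathbf G=\mathbf G'\times\mathbf G''$ with non-trivial factors such that $(\Delta\cap\mathbf G')(\Delta\cap\mathbf G'')$ has finite index in $\Delta$. In the first case the subgroup has finite abelianization, by Margulis' normal subgroup theorem \cite[Chapter IV]{Ma}.

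The idea of the next proof, that higher rank forces a relation and a relation yields a combination of Gaussians, is due to Radchenko and Stoller \cite{RS}.

\begin{proposition}\label{discrete}
Suppose that $\g$ has real rank at least two and that $\Ga$ is discrete. Then $F$ does not act faithfully on $D$, and $I_1\cap I_2\cap V$ is infinite dimensional.
\end{proposition}

\prf
Apply the theorem just quoted to $\Ad(\Ga)$ and $\Delta=\Ad n(L_1)$. In the first case $\Ad\circ\rho$ is not injective, because $F$ maps onto $\Z$. In the second case both $\Delta\cap\mathbf G'$ and $\Delta\cap\mathbf G''$ are non-trivial, as $\n$ lies in no proper ideal. Choose non-trivial $a,b\in L_1$ mapping into these two groups, and a non-trivial $c\in L_2$. The commutator of $a$ and $cbc^{-1}$ is a non-empty reduced word in the kernel of $\Ad\circ\rho$.

Each of the countably many non-trivial elements of $\Ad(\Ga)$ fixes only a null set in $D$. So there are infinitely many free orbits. Let $\mathcal O$ be one of them. Form the graph whose vertices are the $n(L_1)$-orbits and the $\bar n(L_2)$-orbits in $\mathcal O$, and in which each $\tau\in\mathcal O$ is an edge joining its two orbits. This graph is the quotient of the Bass--Serre tree of $F$ \cite[I.4]{Se} by the kernel of $\Ad\circ\rho$. The kernel acts freely on the tree, since each $L_j$ acts faithfully on $D$. So the graph is connected and contains a cycle. Its automorphisms are transitive on the infinitely many edges, so it contains a second cycle. Joining the two, we get a finite subgraph with more edges than vertices.

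Let $f=\sum c_\tau\ph_\tau$, where $\tau$ runs over the edges of this subgraph. By (\ref{nodes}), the $\ph_\tau$ in one $n(L_1)$-orbit have proportional restrictions to $Z_1$. Likewise the $\hat\ph_\tau$ in one $\bar n(L_2)$-orbit have proportional restrictions to $Z_2$. Hence one linear equation for each vertex ensures $f\in I_1\cap I_2$, and there is a solution $f\ne0$. Different orbits $\mathcal O$ give linearly independent solutions.
\qed

\section{Dense subgroups}

In this section $S$ is any connected Lie group whose Lie algebra satisfies $\s=[\s,\s]$. Such a group is unimodular. We fix a Haar measure and regard integrable functions of compact support as elements of $\CE'(S)$, so that $(g*\phi)(x)=\phi(g^{-1}x)$. For groups which are not discrete, the next theorem takes the place of a relation.

\begin{theorem}\label{dense}
Let $\Delta\subset S$ be a dense subgroup. There is a finite set $\Sigma\subset\Delta$ with
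$$
\s\ \subset\ \sum_{\sigma\in\Sigma}(\sigma-1)*\CE'(S).
$$
In particular, $H_0(\Delta,E)=H_0(\s,E)$ for every smooth representation of $S$ on a Fr\'echet space $E$.
\end{theorem}

Fix a left invariant Riemannian metric on $S$. Write $|g|$ for the distance from $g$ to the identity and $B_r=\{|g|\le r\}$. Then $|gh|\le|g|+|h|$ and $|g^{-1}|=|g|$, and left translations preserve the $C^1$-norm.

We need two lemmas. The first is the approximation theorem of Solovay and Kitaev \cite{Ki}; see \cite{Gl} for non-compact groups. For compact groups Dolgopyat \cite{Do} has used such approximations to control small divisors. We include the proof because the whole word has to stay in a compact set.

\begin{lemma}\label{SK}
There are a finite symmetric set $\Sigma\subset\Delta$ and constants $C,c,R$ with the following property. For $0<\delta<\frac12$, every $g\in B_2$ lies within distance $\delta$ of a word $\sigma_1\cdots\sigma_l$ in $\Sigma$ such that $l\le C\log^c(1/\delta)$ and $\sigma_i\cdots\sigma_l\in B_R$ for all $i$.
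\end{lemma}

\prf
Choose a basis of $\s$ of the form $[U_i,U_i']$, $1\le i\le m$. For small $\eps$ and $|y|\le\eps$ write $\log y=\sum t_i[U_i,U_i']$, and put
$$
a_i=\exp(t_i\eps^{-1/2}U_i),\qquad b_i=\exp(\eps^{1/2}U_i').
$$
If $a_i',b_i'$ are within $\eps$ of $a_i,b_i$, the Campbell--Hausdorff formula gives
$$
\log[a_i',b_i']=t_i[U_i,U_i']+O(\eps^{3/2}).
$$
So there is $\eps_0<\frac12$ such that for all $\eps\le\eps_0$ we have $|a_i|,|b_i|\le\eps^{1/3}$, and $\prod_i[a_i',b_i']$ is within $\eps^{4/3}$ of $y$.

Let $\eps_{k+1}=\eps_k^{4/3}$. Choose $\Sigma$ so that every $g\in B_2$ is within $\eps_0$ of an element $w_0(g)\in\Sigma$. Suppose that a word $w_k(g)$ within $\eps_k$ of $g$ has been defined for every $g\in B_2$. Apply the above to $y=w_k(g)^{-1}g$ and $\eps=\eps_k$, and set
$$
w_{k+1}(g)=w_k(g)\prod_{i=1}^m[w_k(a_i),w_k(b_i)].
$$
This word is within $\eps_{k+1}$ of $g$ and has length $(4m+1)^{k+1}$. The least $k$ with $\eps_k\le\delta$ gives the bound on $l$.

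We claim that every initial segment $p$ of $w_k(g)$ satisfies $|p|\le|g|+R_k$, where $R_0=\eps_0$ and $R_{k+1}=R_k+(8m+2)\eps_k^{1/3}$. As a group element, an initial segment of a word $w^{-1}$ equals $w^{-1}$ times an initial segment of $w$. So an initial segment of $w_{k+1}(g)$ which goes beyond $w_k(g)$ is the product of $w_k(g)$, of at most $4m$ elements of norm at most $2\eps_k^{1/3}$, and of an initial segment of some $w_k(a_i)$ or $w_k(b_i)$. The claim follows by induction. The sequence $R_k$ is bounded, so the initial segments are uniformly bounded, and hence so are the final segments.
\qed

\begin{lemma}\label{cobound}
Let $\phi\in C^1(S)$ have support in $B_1$ and integral zero. Then $\phi=\sum_{\sigma\in\Sigma}(\sigma-1)*u_\sigma$ with integrable functions $u_\sigma$ of compact support.
\end{lemma}

\prf
Fix a smooth $\psi\ge0$ with support in $B_1$ and integral one. Given a small $\delta$, partition $B_2$ into finitely many Borel sets, of measures $m_j$, such that the $j$-th set lies within $2\delta$ of a word $\gamma_j$ as in Lemma \ref{SK}.

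For $x\in B_1$ the functions $g\mapsto\psi(gx)$ and $g\mapsto\phi(g^{-1}x)$ are supported in $B_2$ and have integrals $1$ and $0$. Comparing the integrals with Riemann sums, we get, uniformly for $x\in B_1$,
$$
\kappa(x):=\sum_jm_j\psi(\gamma_jx)=1+O(\delta),\qquad\sum_jm_j\phi(\gamma_j^{-1}x)=O(\delta\|\phi\|_{C^1}).
$$
The $C^1$-norm of $\kappa$ is bounded independently of $\delta$. Fix $\delta_0<\frac12$ such that $\kappa\ge\frac12$ on $B_1$ for $\delta\le\delta_0$, and put
$$
\phi_j(x)=m_j\,\psi(\gamma_jx)\,\phi(x)/\kappa(x).
$$
Then $\sum\phi_j=\phi$ and $\sum\|\phi_j\|_1=\|\phi\|_1$. The function $\phi'=\sum_j\gamma_j*\phi_j$ has integral zero, and
$$
\phi'(x)=\psi(x)\sum_jm_j\,(\phi/\kappa)(\gamma_j^{-1}x).
$$
So $\phi'$ is again supported in $B_1$. With a constant $C_1\ge1$ independent of $\phi$ and $\delta$,
\begin{equation}\label{step}
\|\phi'\|_{C^1}\le C_1\|\phi\|_{C^1},\qquad\|\phi'\|_1\le C_1\delta\,\|\phi\|_{C^1}.
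\end{equation}
Now apply the identity
\begin{equation}\label{tele}
\sigma_1\cdots\sigma_l-1=\sum_{i=1}^l(\sigma_i-1)\,\sigma_{i+1}\cdots\sigma_l
\end{equation}
to each $\gamma_j$. It gives $\phi-\phi'=\sum_\sigma(\sigma-1)*v_\sigma$, where the $v_\sigma$ are supported in $B_{R+1}$ and
$$
\sum_\sigma\|v_\sigma\|_1\le C\log^c(1/\delta)\,\|\phi\|_1.
$$

We iterate this step. Let $\phi^{(0)}=\phi$, and let $\phi^{(k+1)}=(\phi^{(k)})'$ be formed with $\delta=\delta_0(2C_1)^{-k}$. By (\ref{step}) we have $\|\phi^{(k)}\|_{C^1}=O(C_1^k)$, and then $\|\phi^{(k)}\|_1=O(2^{-k})$. The functions $v_\sigma^{(k)}$ of the $k$-th step have $L^1$-norm $O((k+1)^c\,2^{-k})$. Hence $u_\sigma=\sum_kv_\sigma^{(k)}$ converges in $L^1(B_{R+1})$ and has the required property.
\qed

\noindent{\bf Proof of Theorem \ref{dense}:}
Let $\Omega$ be the sum of the squares of a basis of $\s$. The operator $T\mapsto T*\Omega^N$ is elliptic of order $2N$. It has a local fundamental solution at the identity, which is smooth elsewhere and of class $C^2$ if $2N>\dim S+2$. Cutting it off, we obtain
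$$
1=\phi_1*\Omega^N+\phi_2
$$
in $\CE'(S)$, with $C^2$-functions $\phi_1,\phi_2$ supported in $B_1$. For $X\in\s$ the functions $X*\phi_i$ are of class $C^1$ and have integral zero. So Lemma \ref{cobound} applies to both terms of $X=(X*\phi_1)*\Omega^N+X*\phi_2$.

It follows that $\s E\subset\sum_{\gamma\in\Delta}(\gamma-1)E$. The reverse inclusion comes from (\ref{tele}) and the formula $(\exp X-1)v=X\int_0^1\exp(tX)v\,dt$.
\qed

\section{The case of higher rank}

We return to the notation of Section 2.

\begin{proposition}\label{nondiscrete}
Suppose that $\Ga$ is not discrete. Then there is a non-zero ideal $\s\subset\g$ such that for every $\CE'(G)$-stable subspace $E\subset\CS$,
$$
\s E\ \subset\ (I_1\cap E)+(I_2\cap E).
$$
\end{proposition}

\prf
Let $S$ be the identity component of the closure of $\Ga$. Its Lie algebra $\s$ is non-zero and stable under $\Ad(\Ga)$. By Zariski density it is an ideal, hence semisimple. As $S$ is open in the closure of $\Ga$, the group $\Ga\cap S$ is dense in $S$. So its commutator subgroup $\Delta$ is dense in $[S,S]=S$.

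By (\ref{nodes}) and (\ref{tele}), the operator $\chi(w)^{-1}\rho(w)-1$ maps $E$ into $(I_1\cap E)+(I_2\cap E)$ for every $w\in F$. Each $\sigma\in\Delta$ is of the form $\rho(w)$ with $w\in[F,F]$, and then $\chi(w)=1$. So $\sigma-1$ maps $E$ into this sum, and Theorem \ref{dense} gives the claim.
\qed

Here is a first consequence.

\begin{corollary}\label{free}
Let $W$ consist of the diagonal $n\times n$ matrices and suppose that $\Ga$ is not discrete. Then for any $g,h\in\CS$ there is $f\in\CS$ with $f=g$ on $\sqrt{\La_1}$ and $\hat f=\hat h$ on $\sqrt{\La_2}$.
\end{corollary}

\prf
Here $\g=\mathfrak{sl}_2(\R)^n$, so $\s$ contains one of the factors, say the $j$-th. An element of this factor acts as a non-zero multiple of $4\pi^2x_j^2-\partial_j^2$. The Hermite expansion shows that this operator is bijective on $\CS$. Hence $\CS=I_1+I_2$. Write $g-h=f_1+f_2$ accordingly and take $f=g-f_1$.
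\qed

For example, let $\La$ be the ring of integers of a totally real field of degree $n\ge2$, and let $\La_1=\La_2=t\La$ with $t$ transcendental. No non-zero element of $L_1$ has a zero coordinate. For such an element $A$ the trace of $\Ad(n(A)\bar n(A))$ is $\sum_j((2-4A_j^2)^2-1)$, which is transcendental. This excludes both cases of the theorem of Benoist and Miquel. So the corollary applies, no matter how small $t$ is.

\medskip
\noindent{\bf Proof of Theorem \ref{main}(i):}
As in \cite{Ad}, we produce functions vanishing at the nodes by interpolating on larger sets. Write $\La_j=a_j+\La_j^0$ with lattices $\La_j^0$, and let $\La_j'=a_j+\frac12\La_j^0$. Denote the objects attached to $\La_1',\La_2'$ by a prime. Then $Z_j\subset Z_j'$ and $I_j'\subset I_j$. We show that $I_1\cap I_2\cap V$ is infinite dimensional. If $\Ga'$ is discrete, this follows from Lemma \ref{algebra} and Proposition \ref{discrete}.

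Suppose that $\Ga'$ is not discrete, and let $\s$ be the ideal which Proposition \ref{nondiscrete} attaches to it. By Lemma \ref{algebra} there is $A\ne0$ with $X_A\in\s$. This element acts as multiplication by $\pi iq_A$. Choose $\lambda\in\La_1^0$ and $B\in L_1$ with $\lambda(B)=1$. For $k\ge1$ the function
$$
g_k=q_A^k\,\big(e^{2\pi iq_B}-\chi_1(B)\big)\,\ph_{iI}
$$
lies in $X_AV$ and vanishes on $Z_1$. By Proposition \ref{nondiscrete} there is $f_k\in V$ with
\begin{equation}\label{fk}
f_k=g_k\ \text{ on }Z_1',\qquad\hat f_k=0\ \text{ on }Z_2'.
\end{equation}
In particular $f_k\in I_1\cap I_2\cap V$.

On the subset $Z=Q^{-1}(\La_1+\lambda/2)$ of $Z_1'$ we have $f_k=-2\chi_1(B)\,q_A^k\,\ph_{iI}$. So the $f_k$ are linearly independent if $q_A$ takes infinitely many values on $Z$. By (b) the map $Q$ is a submersion at some point, and thus its image contains a non-empty open cone. After shrinking the cone we have $|\mu(A)|\ge c|\mu|$ for all $\mu$ in it, with $c>0$. An open cone contains arbitrarily large points of any affine lattice. Hence $q_A$ is unbounded on $Z$.
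\qed

\section{Rank one}

To complete the proof of Theorem \ref{main}, assume that every non-zero element of $W$ is invertible. The argument is a higher order version of the use of Wirtinger's inequality in \cite{KNS}; compare also \cite{Ad}. All constants below are independent of $\eps$.

\begin{lemma}\label{mesh}
If $\La\subset W^*$ is $\eps$-dense and $\eps\le1$, then every $x\in\R^d$ lies within $C\sqrt\eps/\jb x$ of $Q^{-1}(\La)$.
\end{lemma}

\prf
The map $Q$ is a submersion at every $x\ne0$. By compactness of the unit sphere and homogeneity, there are $c,C>0$ with the following property. If $x\neq0$ and $|\mu-Q(x)|\le c|x|^2$, then $\mu=Q(x')$ for some $x'$ with $|x'-x|\le C|\mu-Q(x)|/|x|$. For $|x|^2\ge\eps/c$ the distance in question is thus at most $C\eps/|x|$, which implies the claim. Any other $x$ lies within $\sqrt{\eps/c}$ of such a point.
\qed

\noindent{\bf Proof of Theorem \ref{main}(ii):}
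Fix an integer $k>d/2+1$. On the unit ball the Sobolev inequality reads $\|u\|_{C^1}\le C(\|u\|_2+\|\nabla^ku\|_2)$. If the zeros of $u$ are $\delta$-dense in the ball, then $\|u\|_2\le C\delta\|u\|_{C^1}$. For small $\delta$ it follows that $\|u\|_2\le\|\nabla^ku\|_2$.

Let $f\in I_1\cap I_2$. For $y\in\R^d$ let $B(y)$ be the ball of radius $r(y)=\eps^{1/4}/\jb y$ around $y$. By the lemma, the zeros of $f$ are $C\eps^{1/4}r(y)$-dense in $B(y)$. For small $\eps$, rescaling gives
$$
\int_{B(y)}|f|^2\le r(y)^{2k}\int_{B(y)}|\nabla^kf|^2.
$$
Multiply by $r(y)^{-2k-d}$ and integrate over $y$. Since $r(x)$ and $r(y)$ are comparable for $|x-y|\le1$, we obtain
$$
\int\jb x^{2k}|f|^2\le C\eps^{k/2}\int|\nabla^kf|^2\le C'\eps^{k/2}\int\jb\xi^{2k}|\hat f|^2.
$$
The same holds with $f$ and $\hat f$ interchanged. If $C'\eps^{k/2}<1$, this forces $f=0$.
\qed

Finally we derive Theorem \ref{roots}. Its first assertion is Theorem \ref{main}(i) for the diagonal matrices, where $H=\{\pm1\}^n$. Now let $\La_1=\La_2$. The Fourier transform is a multiple of the action of an element $\iota\in G$, which acts on $D$ by $\tau\mapsto-\tau^{-1}$ and conjugates $n(A)$ into $\bar n(A)$. So the Fourier transform is an involution of $V$.

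If $\Ga'$ is not discrete, then by (\ref{fk}) the eigenfunctions $f_k\pm\hat f_k$ agree with $g_k$ on $Z_1'$. For either sign they therefore vanish on $Z_1$ and are linearly independent.

If $\Ga'$ is discrete, let $L_1'*\Z/2$ act on $D$ through $n$ and $\iota$. This group contains $L_1'*L_2'$, so the action is not faithful. We repeat the construction of the graph in Proposition \ref{discrete}, with the pairs $\{\tau,\iota\tau\}$ as the vertices of the second kind. The Fourier transform interchanges the lines spanned by $\ph_\tau$ and $\ph_{\iota\tau}$. Hence, for a given sign, $\hat f=\pm f$ amounts to one linear equation for each such vertex, and the same count applies. This proves Theorem \ref{roots}.
\qed

\end{document}
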